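\documentclass[a4paper,english]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb,tikz}

\newcommand{\PK}{\mathsf{PK}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\sel}{\mathsf{sel}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}

\title{Automating Bounded-Depth Frege on CNF Formulas is NP-Hard}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of proof search in bounded-depth Frege systems.
Atserias and M\"uller~\cite{AM} showed that automating resolution is NP-hard.
Papamakarios~\cite{Pap} extended this to every fixed depth, but for inputs whose own depth grows with that of the proof system.
For CNF inputs the question remained open.
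We show that, for every fixed $d\ge1$, automating depth-$d$ Frege is NP-hard already on 3-CNF formulas.
In fact, for every constant~$c$, it is NP-hard to distinguish formulas with a refutation of size $S$ from formulas with no refutation of size $S^c$.
To prove this, we, like Berkholz, Lichter, and Vinall-Smeeth~\cite{BLV}, xorify the structure behind a formula instead of the formula itself, using twins and grids in the style of Cai, F\"urer, and Immerman.
Our grids are built over the non-abelian group $S_3$, so that they can express arbitrary clauses.
We analyze them with a new switching lemma that is tight up to a constant factor.
\end{abstract}

\section{Introduction}

A basic question about any proof system is whether its short proofs can be found efficiently.
A system is \emph{automatable}~\cite{BPR} if some algorithm, given an unsatisfiable formula, outputs a refutation in time polynomial in the size of the formula and of its shortest refutation.
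Atserias and M\"uller~\cite{AM} proved that resolution is not automatable unless $\mathrm{P}=\mathrm{NP}$.
The same is now known for $k$-DNF resolution with constant $k$~\cite{Gar}, for cutting planes~\cite{GKMP}, and for Nullstellensatz and polynomial calculus~\cite{dRGNPRS}.

In this paper we consider bounded-depth Frege.
We write $\PK_d$ for the system whose lines are disjunctions of formulas of depth at most $d$, so $\PK_0$ is resolution.
Two kinds of hardness results are known.
For sufficiently large depth, automatability fails under cryptographic assumptions~\cite{BDGMP,ACG}.
For every depth, Papamakarios~\cite{Pap} proved NP-hardness, but the depth of his input formulas grows with $d$.
For CNF formulas, which are the usual input of a proof search algorithm, NP-hardness was not known.
Arteche, de Rezende, Khaniki, and Risse~\cite{AdRKR} recently highlighted this problem and gave evidence that it needs a new approach.
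Our first theorem solves it.

\begin{theorem}\label{thm:main}
For every $d\ge1$, the system $\PK_d$ is not automatable on 3-CNF formulas unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}

\noindent The theorem follows from a reduction with an arbitrarily large polynomial gap.
The \emph{bottom fan-in} of a refutation is the largest fan-in of a connective that has a literal among its arguments.

\begin{theorem}\label{thm:gap}
For all integers $d,c\ge1$, there is a polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to a 3-CNF formula $G$ and a number $S$, with $|G|\le S\le|\varphi|^{O(1)}$, such that
\begin{enumerate}
\item if $\varphi$ is satisfiable, then $G$ has a $\PK_d$ refutation of size at most $S$ and bottom fan-in at most $\log S$, and
\item if $\varphi$ is unsatisfiable, then $G$ has no $\PK_d$ refutation of size at most $S^c$.
\end{enumerate}
\end{theorem}

\noindent By the bound on the fan-in, Theorem~\ref{thm:main} also holds for the `half-depth' systems, in which the bottom fan-in is at most logarithmic in the proof size.
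The weakest of these is $\mathrm{Res}(\log)$.
Our gap is only polynomial, so we do not rule out automatability in quasi-polynomial time.

\subparagraph*{The Atserias--M\"uller Reduction and Its Limits.}
Atserias and M\"uller map $\varphi$ to a formula stating that $\varphi$ has a small resolution refutation.
A satisfying assignment for $\varphi$ disproves this statement quickly.
If there is none, an adversary can pretend that the exponentially large decision tree for $\varphi$ fits into polynomially many nodes.
The adversary succeeds against resolution because resolution cannot prove the weak pigeonhole principle efficiently~\cite{dRGNPRS}.
Bounded-depth Frege proves this principle in quasi-polynomial size~\cite{PWW}, and it proves many resolution lower bounds in quasi-polynomial size as well~\cite{AdRKR}.

Papamakarios neutralizes the additional depth by substituting deep formulas for the variables.
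To the same end, one could \emph{xorify}, that is, replace every variable by a parity of fresh variables.
But these parities would need polylogarithmically many arguments.
The result would no longer be a small CNF formula, and naming partial sums by extension variables would expose the very values that we want to hide.

\subparagraph*{Our Techniques and a New Switching Lemma.}
Berkholz, Lichter, and Vinall-Smeeth~\cite{BLV} met an analogous obstacle in their trade-offs for tree-like resolution, where xorification leaves the class of graph isomorphism formulas.
Their remedy is to xorify the underlying graphs.
They replace vertices by twins, and they work with compressed Cai-F\"urer-Immerman (CFI) graphs over grids~\cite{CFI,GLNS}, in which a twist can be moved along paths that avoid the few positions under observation.
A similar construction lets us stay within the class of small CNF formulas.
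We use none of their theorems, and our proofs are self-contained.

We write a formula as a system of equations $X_1X_2=X_3X_4$ over the symmetric group $S_3$ and view every equation as a square.
We then subdivide every square into an $m\times m$ grid.
A variable thereby becomes a product of $m$ shares, while every constraint still has constant size.
As in CFI graphs, the value of a variable can be pushed onto any one of many paths through the grid.
Because the group is not abelian, this hides the variables of arbitrary clauses, and not only those of linear equations.

The choice of $m$ is delicate.
A line of $\PK_d$ of size $2^{O(\tau)}$ can evaluate a product of $\tau^d$ shares.
So for $m\le(\log S)^d$, short resolution refutations survive the subdivision.
On the other hand, we show that some $m=O((\log S)^{d-1})$ suffices for random restrictions to turn every \emph{formula} in a refutation of size $S^c$ into a shallow decision tree.
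Only the outermost disjunctions remain.
The two bounds are just one logarithmic factor apart, so the switching lemma has to be almost lossless.
Ours shrinks the grids by a factor of $O(w)$ for terms of width $w$.

\subparagraph*{From Shallow Trees to Resolution.}
After switching, lines are disjunctions of trees of logarithmic height.
Such lines may still be too expressive for the adversary, and here we use twins.
Giving every variable polynomially many twins reduces the height to a constant $k$ that depends only on $c$ and $d$.
Giving every node of the alleged refutation $4^k$ twins then reduces each line to a decision tree that reads few nodes.
Against such lines the adversary wins.

\subparagraph*{Further Related Work.}
Our base formula is a simplified form of the one in~\cite{AM}, and its upper bound goes back to Pudl\'ak~\cite{Pud}.
Selecting among copies of a block of variables is taken from~\cite{dRGNPRS}, and Lemma~\ref{lem:blocks} follows the small-restriction method of Segerlind, Buss, and Impagliazzo~\cite{SBI}.
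Encoding Boolean logic by commutators is due to Barrington~\cite{Bar}; see also~\cite{GR}.
Instances of polylogarithmic size were used to separate depths in~\cite{IK}, and upper bounds for parity reasoning in bounded depth appear in~\cite{GIRS}.
H\aa stad~\cite{Has} and H\aa stad and Risse~\cite{HR} proved switching lemmas for Tseitin formulas with restrictions that contract a grid along random paths, as ours do.
Our analysis is different.
It adapts Kelley's form~\cite{Kel} of Razborov's encoding argument, in which the decoder is given a total assignment.
Evaluations of proofs by decision trees originate in~\cite{KPW,PBI}.

\section{Preliminaries}

We write $[R]:=\{1,\dots,R\}$. Logarithms are to base $2$.

\subparagraph{Bounded-Depth Frege.}
We use the Tait-style calculus $\PK$, as in~\cite{Kra,AdRKR}.
A \emph{formula} is a literal or has the form $\bigwedge\Phi$ or $\bigvee\Phi$ for a finite set $\Phi$ of formulas.
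Negation is defined by De Morgan's laws.
The \emph{depth} of a formula is the nesting depth of its connectives.
A \emph{cedent} is a finite set of formulas, read as their disjunction, and a \emph{clause} is a cedent of literals.
A \emph{refutation} of a CNF formula $G$ is a sequence of cedents that ends in the empty cedent.
Each cedent is a clause of $G$, is an axiom $\{x,\neg x\}$, or follows from earlier cedents by one of these rules.
\begin{enumerate}
\item {\bf Weakening:} from $\Gamma$ infer any superset of $\Gamma$.
\item {\bf Disjunction:} from $\Gamma\cup\Phi$ infer $\Gamma\cup\{\bigvee\Phi\}$.
\item {\bf Conjunction:} from $\Gamma\cup\{A\}$ for all $A\in\Phi$ infer $\Gamma\cup\{\bigwedge\Phi\}$.
\item {\bf Cut:} from $\Gamma\cup\{A\}$ and $\Gamma\cup\{\neg A\}$ infer $\Gamma$.
\end{enumerate}
The \emph{size} counts all occurrences of cedents, connectives, and literals.
In $\PK_d$, all formulas have depth at most $d$.

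\subparagraph{Pointers.}
A \emph{pointer} $p$ with range $[R]$ consists of Boolean variables $e_2,\dots,e_R$.
\emph{Setting $p$ to $i$} makes exactly $e_2,\dots,e_i$ true.
We write $[p\ne i]$ for the clause $\neg e_i\vee e_{i+1}$, in which $e_1$ and $e_{R+1}$ are omitted.
If $p$ is set to $j$, this clause is true exactly if $j\neq i$.
From the cedents $\Gamma\cup[p\ne i]$ for all $i\in[R]$, we obtain $\Gamma$ by $R-1$ cuts.
We call this \emph{eliminating} $p$.
To \emph{split} a clause $\ell_1\vee\dots\vee\ell_R$, we replace it by the clauses $[p\ne i]\vee\ell_i$ for a fresh pointer $p$.
They have width at most $3$, they all hold if $p$ is set to a true literal, and eliminating $p$ recovers the original clause.

\subparagraph{Constraint Systems and Reductions.}
A \emph{constraint system} is a set of constraints on variables with finite domains.
A \emph{term} is a partial assignment, and its \emph{width} is the size of its domain.
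Decision trees never repeat a query along a path.
A \emph{branch} is the term given by a path from the root to a leaf.
It is a \emph{$1$-branch} if the leaf is labeled $1$.

A \emph{reduction} $\rho$ from a system $\cC$ to a system $\cC'$ maps every assignment $\zeta$ for $\cC'$ to an assignment $\rho(\zeta)$ for $\cC$.
We require that, for every constraint $C$ of $\cC$, the statement `$\rho(\zeta)$ satisfies $C$' is always true or is implied by a single constraint of $\cC'$.
The reduction is \emph{$a$-local} if every variable of $\rho(\zeta)$ depends on at most $a$ variables of $\zeta$.
A partial assignment $\alpha$ for $\cC'$ \emph{forces} a term $T$ over $\cC$ if $\rho(\zeta)\supseteq T$ for all total $\zeta\supseteq\alpha$.

\section{A Compressed Decision Tree}\label{sec:base}

In this section we define the base formula $H_0$.
It states that the complete decision tree for $\varphi$ can be folded into polynomially many nodes per level.

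Let $\varphi$ have variables $z_1,\dots,z_n$ and clauses $C_1,\dots,C_M$, where $M=O(n^3)$.
Fix a constant $k\ge1$, to be chosen in Section~\ref{sec:final}, and put $K:=n^{2k+1}$ and $W:=3K$.
By adding unused variables, we may assume that $n$ is large in terms of all constants.
There are $W$ \emph{nodes} on each of the levels $0,\dots,n$, and one node on level $0$ is the \emph{root}.
Every node $v$ owns a \emph{block} of variables.
The block contains a variable $y_{v,\ell}$ for every literal $\ell$ over $z_1,\dots,z_n$, meaning that $v$ is compatible with $\ell$.
If $v$ is on a level $i<n$, the block also contains two pointers $p_{v,0},p_{v,1}$ ranging over level $i+1$.
If $v$ is on level $n$, it contains one pointer $p_v$ with range $[M]$.
The formula $H_0$ has three types of clauses.
\begin{itemize}
\item \emph{Root Clauses:} $y_{v,\ell}$ for the root $v$ and every $\ell$.
\item \emph{Edge Clauses:} $[p_{v,b}\ne v']\vee\neg y_{v,\ell}\vee y_{v',\ell}$ for all $v$ on a level $i<n$, all $v'$ on level $i+1$, all $b\in\{0,1\}$, and all $\ell$ that are not falsified by $z_{i+1}=b$.
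\item \emph{Leaf Clauses:} $[p_v\ne j]\vee\neg y_{v,\ell}$ for all $v$ on level $n$, all $j\in[M]$, and all $\ell\in C_j$.
\end{itemize}
Every clause has width at most $4$ and mentions at most two blocks.

\begin{lemma}\label{lem:base-upper}
If $\varphi$ is satisfiable, then $H_0$ has a resolution refutation of size $O(n^{4k+5})$ in which every inference mentions at most two blocks.
\end{lemma}
\begin{proof}
Let $L$ be the set of the $n$ literals that are true under a satisfying assignment.
We derive $N_v:=\bigvee_{\ell\in L}\neg y_{v,\ell}$ for all nodes $v$, starting from level $n$.
On that level, $[p_v\ne j]\vee N_v$ is a weakening of a leaf clause because $C_j$ meets $L$, and we eliminate $p_v$.
On a level $i<n$, let $b$ be the value of $z_{i+1}$.
Resolving $N_{v'}$ with $n$ edge clauses gives $[p_{v,b}\ne v']\vee N_v$, and we eliminate $p_{v,b}$.
For the root, $N_v$ contradicts the root clauses.
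Altogether there are $O(n^2W^2+WM)$ clauses, each of width $O(n)$.
\end{proof}

\subparagraph*{The Adversary.}
A \emph{label} for a node on level $i$ is either `void' or an assignment $u\in\{0,1\}^i$ to $z_1,\dots,z_i$.
An assignment to the blocks of a set $D$ of nodes is a \emph{position} if some nodes, including the root and all of $D$, can be labeled as follows.
The root has the empty string as its label.
If $v\in D$ is void, then all $y_{v,\ell}$ are $0$ and the pointers of $v$ are set to their first value.
If $v\in D$ has label $u$, then $y_{v,\ell}=0$ exactly for the literals falsified by $u$.
In this case, $p_{v,b}$ is set to a node with label $ub$ or, on level $n$, the pointer $p_v$ is set to a clause falsified by $u$.

Restricting a position to fewer blocks yields a position.
A position satisfies all clauses of $H_0$ whose blocks it assigns.
Over all positions, a block takes at most $V:=2^{n+1}W^2M$ values, and $\ln V=O(n)$.

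\begin{lemma}\label{lem:extend}
If $\varphi$ is unsatisfiable, then every position with fewer than $K$ blocks extends to a position that also assigns any one given block.
\end{lemma}
\begin{proof}
Keep only the labels of the root, of $D$, and of the nodes that non-void nodes of $D$ point to.
These are at most $3K-2$ labels.
If the new node has no label, declare it void.
If it has a label $u$ and is on a level $i<n$, give the labels $u0$ and $u1$ to two unlabeled nodes on level $i+1$ and point to them.
If it has a label $u$ and is on level $n$, point to a clause falsified by $u$.
\end{proof}

\section{Twinned Formulas}\label{sec:twins}

We now introduce twins twice, first for blocks and then for single variables.

\subparagraph*{Twinned Blocks.}
For every node $v$, take a \emph{selector} $\sel_v$ that consists of $2k$ fresh variables.
For every $a\in\{0,1\}^{2k}$, take a fresh copy of the block of $v$, called its \emph{twin}~$a$.
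Let $C$ be a clause of $H_0$, choose a twin $a_v$ for each block $v$ of $C$, and let $C^a$ be the copy of $C$ on these twins.
The corresponding \emph{guarded clause} is $C^a\vee\bigvee_v(\sel_v\ne a_v)$, where $\sel_v\ne a_v$ is a disjunction of $2k$ literals.
It has width at most $4k+4$.
The 3-CNF formula $H_1$ is obtained by splitting all guarded clauses.
We write $p_D$ for the pointer that splits the guarded clause $D$.

Put $B:=n^{4k+6}$. Then $|H_1|\le B$.

\begin{lemma}\label{lem:h1-upper}
If $\varphi$ is satisfiable, then $H_1$ has a resolution refutation of size at most $B$.
\end{lemma}
\begin{proof}
First recover the guarded clauses.
Then derive all guarded versions of each clause in the refutation from Lemma~\ref{lem:base-upper}.
An inference is repeated for every choice of twins for its two blocks.
If a block disappears from the conclusion, we cut on its selector variables.
The size grows by a factor of $2^{O(k)}$.
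\end{proof}

We define a random reduction from $H_1$ to $H_0$.
For every block, choose the selector uniformly at random.
The selected twin receives the values of the original block, and all other twins are set uniformly at random.
For every guarded clause $D$, choose a uniformly random order of its literals.
Set $p_D$ to the first true literal in this order, or to $1$ if there is none.
If the underlying clause of $H_0$ holds, then $D$ has a true literal, so this is a reduction.
Every variable of $H_1$ depends on at most two blocks.

\begin{lemma}\label{lem:blocks}
There is a constant $c_1=c_1(k)$ with the following property.
Let $\varphi$ be unsatisfiable, let $\sigma\ge1$, and let $\cD$ be a set of terms of width at most $k$ over $H_1$.
With probability at least $1-e^{-\sigma}$, there is a decision tree of height at most $\sigma(c_1n)^{2k}$ that queries blocks of $H_0$ and in which every branch $\gamma$ that is a position satisfies one of the following.
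\begin{enumerate}
\item The position $\gamma$ forces a term of $\cD$.
\item No position that extends $\gamma$ and has at most $K-2k$ blocks forces a term of $\cD$.
\end{enumerate}
A query branches over the at most $V$ values that the block takes in positions.
\end{lemma}
\begin{proof}
An \emph{item} is a literal of a selector or twin variable, or a statement $p_D=\ell$ with $\ell\in D$.
Its \emph{site} is the block to which the literal belongs or the guarded clause $D$, respectively.
The random choices at different sites are independent.

Let $T\in\cD$.
For every $D$ whose pointer is mentioned in $T$, choose some $\ell_D\in D$ such that setting $p_D$ to $\ell_D$ agrees with $T$.
Collect the selector and twin literals of $T$, the literals~$\ell_D$, and the items $p_D=\ell_D$.
If this set contains no complementary literals, it is a \emph{pattern} of $T$.
A pattern contains at most $k$ literals, has at most $2k$ sites, and implies $T$.

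Conversely, suppose that a position with at most $K-2k$ blocks forces $T$.
By Lemma~\ref{lem:extend}, it extends to a position that also assigns the blocks of all these guarded clauses $D$.
Under every total extension of this position, each such $p_D$ is set to a true literal, and so some pattern of $T$ is true.
Hence it suffices to build a tree in which every branch forces some pattern or falsifies an item of every pattern.

A selector literal is \emph{granted} if it is true.
A twin literal is granted if its twin is not selected and the literal is true.
An item $p_D=\ell$ is granted if $\ell$ comes first in the order of $D$.
At a block, a pattern leaves at least $2^k>k$ values for the selector and mentions at most $k$ twins.
So its items at this block are all granted with probability at least $2^{-3k}$.
Thus its items at any given set of sites are all granted with probability at least $q:=(2^{-3k}/(4k+4))^{2k}$.

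Let $Q$ be a set of sites that contains the blocks of each of its guarded clauses.
Fix the random choices at $Q$ and an assignment $\gamma$ to the blocks in $Q$.
This determines the truth value of every item with a site in $Q$.
Discard all patterns with a false item.
We claim that, if each remaining pattern has at most $j$ sites outside $Q$, then for every $\mu\ge1$ a suitable tree of height at most $\mu(c_1n)^j$ exists below $\gamma$ with probability at least $1-e^{-\mu}$.
The lemma is the case $Q=\emptyset$, $j=2k$, and $\mu=\sigma$.

We use induction on $j\le2k$.
If no pattern remains, or if a remaining pattern has no site outside $Q$, then a leaf suffices.
This covers $j=0$.
Otherwise, take a maximal collection of remaining patterns whose sets of sites outside $Q$ are pairwise disjoint.
Suppose it has at least $\mu/q$ members.
Then, with probability at least $1-e^{-\mu}$, some member has all its items outside $Q$ granted.
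All literals of this member are true, hence so are its granted pointer items, and $\gamma$ forces it.

Suppose it has fewer members.
Add their sites to $Q$, together with the blocks of the new guarded clauses, and reveal the random choices there.
Query the at most $4k\mu/q$ new blocks.
By maximality, every remaining pattern now has at most $j-1$ sites outside $Q$.
Apply the induction hypothesis with $\mu':=\mu+(4k\mu/q)\ln V$ to each of the at most $V^{4k\mu/q}$ answers, and take a union bound.
The height is at most $4k\mu/q+\mu'(c_1n)^{j-1}$.
This is at most $\mu(c_1n)^j$ for large enough $c_1$ because $\ln V=O(n)$.
\end{proof}

\subparagraph*{Twinned Variables.}
For every variable $x$ of $H_1$, take twins $x_1,\dots,x_B$ and a pointer $p_x$ with range $[B]$.
For a literal $\ell$ of $x$, let $\ell_i$ be the corresponding literal of $x_i$.
The formula $H_2$ contains the clauses $[p_x\ne i]\vee[p_x\ne j]$ for all $x$ and $i<j$.
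For every clause $C$ of $H_1$ and every choice of an index $i(x)\in[B]$ for each variable $x$ of $C$, it also contains the clause
\[
\bigvee_{\ell\in C}\big([p_x\ne i(x)]\vee\ell_{i(x)}\big),\qquad\text{where $x$ denotes the variable of $\ell$.}
\]
So $H_2$ has width at most $9$.
To obtain a random reduction from $H_2$ to $H_1$, set every $p_x$ to a uniformly random index.
The \emph{chosen} twin with this index receives the value of $x$, and the other twins are set to $0$.

\begin{lemma}\label{lem:variables}
Let $\cT$ be a decision tree of height at most $h$ over $H_2$.
With probability at least $1-2^h(h/B)^k$, no branch of $\cT$ queries $k$ or more chosen twins.
\end{lemma}
\begin{proof}
There are at most $2^h$ branches, and each contains at most $h^k$ sets of $k$ variables.
Such a set consists of chosen twins with probability $B^{-k}$ or $0$.
\end{proof}

\section{Square Systems and Their Grids}\label{sec:squares}

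We now turn $H_2$ into the formula $G$ of Theorem~\ref{thm:gap}.

\begin{definition}[Square System]
A \emph{square system} is a set of equations $X_bX_r=X_lX_t$ over the group $S_3$, in which each of the four \emph{sides} is a variable or a constant, and every variable occurs at most six times in total.
\end{definition}

\noindent We picture an equation as a square with bottom, right, left, and top sides, directed rightwards and upwards.
The equation says that both paths from the lower left to the upper right corner have the same product.

\subparagraph*{From Clauses to Squares.}
Let $\ga\in S_3$ be a transposition and $\gb\in S_3$ a 3-cycle.
We define a square system $\Sigma_0$.
Every occurrence of a literal in $H_2$ gets a variable $F$ and the equation $F\ga=\ga F$.
This equation holds exactly if $F\in\{1,\ga\}$, and we read $F=\ga$ as `the literal is false'.
List the occurrences of each Boolean variable in some order.
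Link consecutive occurrences $F,F'$ by $F\cdot1=F'\cdot1$ if they have the same sign, and by $F\cdot\ga=F'\cdot1$ otherwise.
For a clause with occurrences $F_1,\dots,F_j$, add the equations
\[
F_i\,P_{i-1}=Q_i\,F_i\qquad\text{and}\qquad P_i\,Q_i=P_{i-1}\cdot1\qquad\text{for all }i\in[j].
\]
Here $P_0:=\gb$ and $P_j:=1$ are constants, and the other $P_i$ and $Q_i$ are fresh variables.
Every variable occurs at most six times.

If $P_{i-1}$ is a power of $\gb$, the equations give $P_i=1$ for $F_i=1$, and $P_i=P_{i-1}^2$ for $F_i=\ga$.
No power $\gb^{2^j}$ equals $1$.
So, given $F_1,\dots,F_j\in\{1,\ga\}$, the equations of the clause are solvable exactly if some literal is true.
Computing the $F_i$, $Q_i$, and $P_i$ from the Boolean variables therefore shows the following.

\begin{lemma}\label{lem:to-squares}
There is a $9$-local reduction from $\Sigma_0$ to $H_2$.
\end{lemma}

\subparagraph*{Subdividing Squares.}
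Let $\Sigma$ be a square system and $s$ a power of $3$.
The \emph{subdivision} $\Sigma^{(s)}$ is defined as follows.
Every variable $X$ is replaced by a path of $s$ edges, labeled by fresh variables that we call the \emph{shares} of $X$.
Every occurrence of a constant is replaced by a path whose middle edge carries this constant and whose other edges carry $1$.
Every equation is replaced by a grid with vertex set $\{0,\dots,s\}^2$.
Its boundary is formed by the paths of the four sides, and each of its \emph{inner} edges carries a fresh variable.
The equations of $\Sigma^{(s)}$ are those of all unit squares.
The result is again a square system.
Up to renaming variables, $(\Sigma^{(s)})^{(s')}=\Sigma^{(ss')}$.

To encode a square system by a CNF formula $\Enc(\Sigma)$, represent every variable by three bits via a fixed surjection $\{0,1\}^3\to S_3$.
Every equation is replaced by the clauses that exclude the violating assignments to its at most $12$ bits.
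We also fix one \emph{code} in $\{0,1\}^3$ for each group element.

For a power $m$ of $3$, let $G_m$ be the 3-CNF formula obtained by splitting all clauses of $\Enc(\Sigma_0^{(m)})$.
There is a $4$-local reduction from $G_m$ to $\Sigma_0^{(m)}$: use the codes, and set each pointer to the first true literal of its clause, or to $1$ if there is none.

\begin{lemma}\label{lem:upper}
For every $d\ge1$ there is an integer $c_0$, which depends only on $d$ and in particular not on $k$, such that the following holds for all $m\le(\log B)^d$.
The formula $G_m$ has size at most $B^{c_0}$.
If $H_1$ has a resolution refutation of size at most $B$, then $G_m$ has a $\PK_d$ refutation of size at most $B^{c_0}$ and bottom fan-in at most $c_0\log B$.
\end{lemma}
\begin{proof}[Proof Sketch]
View the subdivision as $d$ consecutive subdivisions, each by a factor of $O(\log B)$.
In each of them, an old variable is the product of its $O(\log B)$ shares, and an old equation is derived by sweeping a path across its grid.
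Substituting the products yields depth $1$ after the first step and costs one more level in every further step.
The full proof is in Appendix~\ref{app:upper}.
\end{proof}

\section{A Switching Lemma for Grids}\label{sec:switching}

In this section, $\Sigma$ is an arbitrary square system and $s=3r$ is a power of $3$.
We put $I:=\{r+1,\dots,2r\}$.

\subsection{Contracting the Grids}

A \emph{cell} is a variable or an equation of $\Sigma$.
The \emph{variables of a cell} are the variable itself or the variables of the equation, respectively.
For every cell $\kappa$, choose a \emph{parameter} $\theta_\kappa\in I$ independently and uniformly.
Constants have the parameter $(s+1)/2\in I$.

Consider the grid of an equation $f$ whose sides have the parameters $\theta_b,\theta_r,\theta_l,\theta_t$.
We map each vertex $(i,j)$ to a corner $(\xi,\eta)\in\{0,1\}^2$ of the square $f$.
Put $\xi=1$ if and only if
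\[
i\ \ge\ \begin{cases}
\theta_b&\text{if } j<\theta_f-r,\\
\theta_f&\text{if }\theta_f-r\le j<\theta_f+r,\\
\theta_t&\text{if } j\ge\theta_f+r.
\end{cases}
\]
Define $\eta$ in the same way, with $i$ and $j$ exchanged and with $\theta_l,\theta_r$ in place of $\theta_b,\theta_t$.
See Figure~\ref{fig:grid}.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.42]
\draw[gray!50,dashed] (3,0)--(3,9) (6,0)--(6,9) (0,3)--(9,3) (0,6)--(9,6);
\draw[thick] (0,0) rectangle (9,9);
\draw[blue,very thick] (5.3,0)--(5.3,1.2)--(4.2,1.2)--(4.2,7.2)--(3.5,7.2)--(3.5,9);
\draw[orange,very thick] (0,5.5)--(1.2,5.5)--(1.2,4.2)--(7.2,4.2)--(7.2,3.4)--(9,3.4);
\fill (4.2,4.2) circle (0.2);
\node[below] at (5.3,0) {$\theta_b$}; \node[above] at (3.5,9) {$\theta_t$};
\node[left] at (0,5.5) {$\theta_l$}; \node[right] at (9,3.4) {$\theta_r$};
\node at (1.5,1.5) {$(0,0)$}; \node at (7.5,1.5) {$(1,0)$};
\node at (1.5,7.5) {$(0,1)$}; \node at (7.5,7.5) {$(1,1)$};
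\end{tikzpicture}
\caption{The four regions of a grid. Only edges that cross a colored path depend on a variable of $\Sigma$. The paths meet in the hub, whose location is given by $\theta_f$.}
\label{fig:grid}
\end{figure}

We have $\xi=0$ for $i\le r$ and $\xi=1$ for $i\ge2r$, and likewise for $\eta$ and $j$.
So an edge or a unit square on which neither $\xi$ nor $\eta$ is constant lies in $\{r,\dots,2r\}^2$.
There, $\xi=1$ means $i\ge\theta_f$, and $\eta=1$ means $j\ge\theta_f$.
Hence no edge changes both coordinates, and exactly one unit square, the \emph{hub}, sees both of them change.

Let $\zeta$ be an assignment for $\Sigma$.
For an edge $uv$, put $Z_{uv}:=1$ if $u$ and $v$ are mapped to the same corner.
Otherwise, $Z_{uv}$ is the value under $\zeta$ of the side that joins their corners, inverted if this side is traversed backwards.
On the path of a side $X$, the edge number $\theta_X$ gets the value of $X$ and all other edges get $1$.
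This does not depend on the surrounding grid, and we use it as the definition of $Z_{uv}$ for all shares.

A vertex is \emph{free} if it is an interior vertex of a grid or of the path of a variable.
Choose $g_u\in S_3$ independently and uniformly for every free vertex $u$, and put $g_u:=1$ for all other vertices.
The assignment $\rho(\zeta)=\rho_{\theta,g}(\zeta)$ gives the edge $uv$ the value
\[
g_u^{-1}\,Z_{uv}\,g_v .
\]
Constant edges receive their prescribed values.
The factors $g_u$ do not affect whether a unit square is satisfied.
The hub is satisfied exactly if $\zeta$ satisfies $f$.
Every other unit square is always satisfied, since it crosses at most one side of $f$ and crosses it back again.
So $\rho$ is a $1$-local reduction from $\Sigma^{(s)}$ to $\Sigma$.

Every variable of $\Sigma^{(s)}$ has at most two \emph{keys}, which do not depend on $\theta$.
The $i$-th share of $X$ has the key $(X,i)$ if $i\in I$.
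An inner edge from $(i-1,j)$ to $(i,j)$ in the grid of $f$ has the key $(f,i')$, where $i'\in I$ and $i'\equiv i\pmod r$.
It also has the key $(X,i)$ if $i\in I$ and the nearer of the bottom and top sides is a variable $X$.
Vertical edges are treated symmetrically.
A term \emph{hits} a cell $\kappa$ if one of its variables has the key $(\kappa,\theta_\kappa)$.

Inspecting the three cases in the definition of $\xi$ and $\eta$ shows the following.
\emph{Whether $\rho(\zeta)\supseteq T$ holds depends only on the values of $\zeta$ on the variables of the cells hit by $T$.}
A term of width $w$ hits at most $w$ equations.

For a set $U$ of variables, let $N(U)$ be the set of cells consisting of $U$, of all equations with a variable in $U$, and of all variables of these equations.

\begin{lemma}\label{lem:hiding}
Let $\omega$ be an assignment for $\Sigma$.
\begin{enumerate}
\item For fixed $\theta$ and random $g$, the distribution of $\rho_{\theta,g}(\omega)$ depends on $\theta$ only through the parameters of the equations violated by $\omega$.
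\item If $\omega'$ differs from $\omega$ only on $U$, then $\rho(\omega')$ is determined by $\omega$, $\omega'$, $\rho(\omega)$, and the parameters of the cells in $N(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first assertion, let $\theta'$ differ from $\theta$ at a single cell, which is a variable or a satisfied equation.
Let $Z$ and $Z'$ be the corresponding edge values, and let $c(u)$ and $c'(u)$ be the corners of a vertex $u$.
It suffices to find elements $h_u$, equal to $1$ at all non-free vertices, with $Z'_{uv}=h_u^{-1}Z_{uv}h_v$.
Then $\rho_{\theta',g}(\omega)=\rho_{\theta,hg}(\omega)$, and $hg$ is distributed like $g$.

Suppose the cell is a satisfied equation $f$.
For a corner $e$, let $\pi(e)$ be the product along the sides of $f$ from $(0,0)$ to $e$, which is well defined.
In the grid of $f$ we have $Z_{uv}=\pi(c(u))^{-1}\pi(c(v))$, and likewise for $Z'$.
Put $h_u:=\pi(c(u))^{-1}\pi(c'(u))$ in this grid and $h_u:=1$ elsewhere.
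On the boundary we have $c=c'$, so $h_u=1$ there.

Suppose the cell is a variable $X$, and consider a grid with bottom side $X$.
The vertices whose corner is changed on account of this side satisfy $r<i<2r$ and $j<r$.
They and all their neighbors have $\eta=0$.
So the same formula for $h_u$ works at these vertices, with $\pi(0,0):=1$ and $\pi(1,0):=\omega(X)$.
The other three sides are symmetric, and the affected regions of different sides are not adjacent.
On the path of $X$, the value $h_u$ depends only on $\theta_X$, $\theta'_X$, and $\omega(X)$.
So the definitions for different occurrences of $X$ agree.

For the second assertion, only the shares of variables in $U$ and the inner edges of equations in $N(U)$ can change.
On these paths and grids, the given parameters determine the values $Z_{uv}$ for both $\omega$ and $\omega'$.
Starting from an end or a corner, where $g_u=1$, we recover all $g_u$ edge by edge from $\rho(\omega)$.
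This determines $\rho(\omega')$.
\end{proof}

\subsection{Short Terms do not Find the Paths}

We now prove the main technical result of the paper.

\begin{lemma}[Switching Lemma]\label{lem:switching}
Let $w,\sigma\ge1$ be integers and $s\ge6^{103}w$.
Let $\cD$ be a set of terms of width at most $w$ over $\Sigma^{(s)}$.
With probability at least $1-2^{-\sigma}$, there is a decision tree of height at most $96\sigma$ over $\Sigma$ such that
\begin{enumerate}
\item every $1$-branch forces a term of $\cD$, and
\item for every $T\in\cD$ there are at most $w$ equations of $\Sigma$ such that the tree outputs $1$ on every $\zeta$ that satisfies these equations and $\rho(\zeta)\supseteq T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an order on $\cD$.
An assignment $\zeta$ \emph{realizes} $T$ if $\rho(\zeta)\supseteq T$ and $\zeta$ satisfies all equations hit by $T$.
A term is \emph{alive} at a partial assignment $\alpha$ if some extension of $\alpha$ realizes it.
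A cell is \emph{settled} if all its variables are in $\dom(\alpha)$.

\subparagraph{The Tree.}
The tree proceeds in stages.
Let $\alpha$ consist of the answers so far.
If no term is alive, output $0$.
Otherwise, let $T$ be the first alive term, and call the unsettled cells hit by $T$ \emph{fresh}.
If there is no fresh cell, then $\alpha$ forces $T$, and we output $1$.
Otherwise, let $U$ be the set of unassigned variables of the fresh cells.
Query all unassigned variables in $N(U)$ and begin the next stage.
Afterwards, every cell in $N(U)$ is settled.

This tree has both required properties; for the second, take the equations hit by $T$.
Every fresh cell causes at most $4\cdot6\cdot4=96$ queries.
It remains to bound the probability that some path has at least $\sigma$ fresh cells in total.

For $u\ge\sigma$, let $E_u$ be the event that the first $J$ stages of some path, for some $J$, have exactly $u$ fresh cells.
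If $E_u$ occurs, fix such stages as a function of $(\theta,g)$.
For $j\in[J]$, let $T_j$ and $U_j$ be the term and the set of stage $j$, and let $\alpha_j$ consist of the answers up to the end of this stage.
Put $\alpha_0:=\emptyset$, and fix an assignment $\zeta_j\supseteq\alpha_{j-1}$ that realizes $T_j$.
The sets $U_j$ are disjoint subsets of $\dom(\alpha_J)$.

Let $\omega$ be a uniformly random assignment for $\Sigma$, independent of $(\theta,g)$.
We say that $\omega$ \emph{fits} if it agrees with $\zeta_j$ on $U_j$ for all $j$, and with $\alpha_J$ on the rest of $\dom(\alpha_J)$.
Then
\begin{equation}\label{eq:fit}
\Pr[E_u\text{ and $\omega$ fits}]\ \ge\ 6^{-96u}\Pr[E_u].
\end{equation}
We show that a fitting $\omega$ allows us to guess $u$ unknown parameters from short advice.

\subparagraph{The Decoder.}
The decoder is given $\omega$, $\rho(\omega)$, and the parameters of the equations violated by $\omega$.
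By the first part of Lemma~\ref{lem:hiding}, all other parameters are still independent and uniform given this information.
The decoder may look up further parameters adaptively.
It may also \emph{guess} a parameter that it has not been given, looked up, or guessed before.
Each guess is correct with conditional probability $1/r$.

The \emph{advice} consists of three parts.
The first lists how many fresh cells each stage has.
The second names, for each fresh cell, a variable of the term and one of the two keys of this variable.
The third lists the values of $\alpha_J$ on the sets $U_j$.
There are at most $2^u(2w)^u6^{4u}$ possible advice strings.

Put $\omega_1:=\omega$.
In stage $j$, the decoder holds an assignment $\omega_j$ that differs from $\omega$ only on $U_1\cup\dots\cup U_{j-1}$, and it has looked up the parameters of $N(U_1\cup\dots\cup U_{j-1})$.
By the second part of Lemma~\ref{lem:hiding}, it can compute $\rho(\omega_j)$.
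It also knows the parameter of every equation violated by $\omega_j$, because such an equation is violated by $\omega$ or contains a changed variable.
So it can find the first term that is realized by $\omega_j$.
For each key $(\kappa,i)$ of this term named by the advice, it guesses $\theta_\kappa=i$.
It lets $U_j$ consist of those variables of the guessed cells that are not in $N(U_1\cup\dots\cup U_{j-1})$, and it looks up the parameters of $N(U_j)$.
It obtains $\omega_{j+1}$ from $\omega_j$ by writing the advised values on $U_j$.

The decoder \emph{succeeds} if all these steps are possible and all $u$ guesses are permitted and correct.
For any fixed advice, this has probability at most $r^{-u}$.

\subparagraph{Correctness.}
Suppose that $E_u$ occurs and $\omega$ fits, and take the advice that describes the fixed stages.
We show by induction on $j$ that the decoder reproduces them.
The assignment $\omega_j$ extends $\alpha_{j-1}$.
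Indeed, the sets $U_1,\dots,U_{j-1}$ have been overwritten, and $\omega$ agrees with $\alpha_{j-1}$ on the rest of its domain.
So every term realized by $\omega_j$ is alive at $\alpha_{j-1}$.
Moreover, $\omega_j$ agrees with $\zeta_j$ on $\dom(\alpha_{j-1})\cup U_j$, and this set contains the variables of all cells hit by $T_j$.
So $\omega_j$ realizes $T_j$.
As $T_j$ is the first alive term, the decoder finds it, and the advised keys yield correct guesses for the fresh cells.

These guesses are permitted.
All cells that were looked up or guessed in earlier stages are settled, so they are not fresh.
A fresh equation has no variable in $U_1\cup\dots\cup U_{j-1}$, as it would otherwise be settled.
On its variables, $\omega$ therefore agrees with $\omega_j$ and thus with $\zeta_j$.
Hence $\omega$ satisfies this equation, and its parameter was not given to the decoder.

So the decoder succeeds for some advice.
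With \eqref{eq:fit}, we obtain
\[
\Pr[E_u]\ \le\ 6^{96u}\big(4\cdot6^4w/r\big)^u\ \le\ 4^{-u}.
\]
Summing over all $u\ge\sigma$ gives at most $2^{-\sigma}$.
\end{proof}

\section{Hardness of Automating Bounded-Depth Frege}\label{sec:final}

It remains to put the pieces together.
Fix $d$ and $c$, take $c_0$ from Lemma~\ref{lem:upper}, and put
\[
k:=4000\,c\,c_0,\qquad S:=B^{c_0},\qquad\sigma:=\lceil c\log S\rceil+2,\qquad t:=96\sigma .
\]
Let $s_0$ and $s$ be the least powers of $3$ with $s_0\ge4\cdot6^{103}$ and $s\ge6^{103}t$.
Put $m:=s_0s^{d-1}$ and $G:=G_m$.
This formula can be computed from $\varphi$ in polynomial time.
We have $m=O((\log B)^{d-1})$, so $m\le(\log B)^d$ for large $n$.
Lemmas~\ref{lem:h1-upper} and~\ref{lem:upper} now give $|G|\le S$ and the first assertion of Theorem~\ref{thm:gap}.

For the second assertion, let $\varphi$ be unsatisfiable and suppose that $\Pi$ is a $\PK_d$ refutation of $G$ of size at most $S^c$.
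Let $\cF$ consist of all subformulas in $\Pi$ and their negations.
Then $|\cF|\le2^{\sigma-1}$.

\begin{definition}[Evaluation]
A \emph{$j$-evaluation} of height $h$ over a constraint system $\cC$ assigns to every $A\in\cF$ of depth at most $j$ a decision tree $\cT_A$ of height at most $h$ over $\cC$, such that the following hold.
We write $f_A$ for the function computed by $\cT_A$.
\begin{enumerate}
\item[(E1)] The tree $\cT_{\neg A}$ is $\cT_A$ with all outputs flipped.
\item[(E2)] For every clause $C$ of $G$ used in $\Pi$, at most one constraint of $\cC$ suffices to imply that $f_\ell=1$ for some $\ell\in C$.
\item[(E3)] If $A=\bigvee\Phi$, then for every $1$-branch of $\cT_A$ there is an $A'\in\Phi$ such that $f_{A'}=1$ on all extensions of this branch.
\item[(E4)] If $A=\bigvee\Phi$ and $A'\in\Phi$, then every $1$-branch of $\cT_{A'}$ implies $f_A=1$ together with at most $t$ constraints of $\cC$.
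\end{enumerate}
\end{definition}

\noindent Evaluations can be carried along an $a$-local reduction.
Replace every query by queries to the not yet queried variables on which it depends.
Each new branch forces an old branch, and each old constraint follows from at most one new constraint.
So (E1)--(E4) are preserved, and the height grows by a factor of at most $a$.

\begin{lemma}\label{lem:evaluation}
There is a $d$-evaluation of height at most $k$ over $H_1$.
\end{lemma}
\begin{proof}
The reduction from $G$ to $\Sigma_0^{(m)}$ gives a $0$-evaluation of height $4$ over $\Sigma_0^{(m)}$.
We show, for $j=1,\dots,d$, that there is a $j$-evaluation of height $t$ over $\Sigma:=\Sigma_0^{(s^{d-j})}$.
For $j=1$, we start from height $w=4$ over $\Sigma^{(s_0)}$.
For $j>1$, we start from height $w=t$ over $\Sigma^{(s)}$.

For every $A=\bigvee\Phi\in\cF$ of depth $j$, apply Lemma~\ref{lem:switching} to the set of all $1$-branches of the trees $\cT_{A'}$ with $A'\in\Phi$.
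Since $|\cF|2^{-\sigma}<1$, a single reduction works for all of these formulas.
Carry the old trees along this reduction, which is $1$-local.
Let $\cT_A$ be the tree provided by the lemma, and define $\cT_{\neg A}$ by (E1).
The two assertions of the lemma give (E3) and~(E4).

For $j=d$, the evaluation is over $\Sigma_0$.
By Lemma~\ref{lem:to-squares}, we obtain a $d$-evaluation of height $9t=864\sigma$ over $H_2$.
Now apply the random reduction from $H_2$ to $H_1$, under which all variables other than the chosen twins become constant.
For large $n$, we have $9t\le B^{1/2}$ and $\sigma\le2cc_0\log B$.
By Lemma~\ref{lem:variables}, the probability that some tree retains height more than $k$ is at most
\[
2^{\sigma}\,2^{864\sigma}\,B^{-k/2}\ \le\ B^{1730cc_0-k/2}\ <\ 1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take the evaluation from Lemma~\ref{lem:evaluation}.
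For every cedent $\Delta$ of $\Pi$, apply Lemma~\ref{lem:blocks} to the set of all $1$-branches of the trees $\cT_A$ with $A\in\Delta$.
Since $S^ce^{-\sigma}<1$, we can fix one reduction from $H_1$ to $H_0$ that works for all cedents.
The resulting trees query at most $h:=\sigma(c_1n)^{2k}$ blocks on each branch.
Both $h$ and $t$ are $o(K)$, so for large $n$ we have $2h+2t+8k\le K-2k$.
All positions below have at most $2h+2t+8k$ blocks, and we extend them by Lemma~\ref{lem:extend} without further mention.

A position \emph{decides} $A$ if it forces a branch of $\cT_A$.
It \emph{verifies} $A$ if this is a $1$-branch.
No position verifies both $A$ and $\neg A$.
Adding at most $2k$ blocks suffices to decide a given formula.
Adding at most two blocks suffices to make a given clause of $H_1$ true, because it follows from one clause of $H_0$.

A cedent $\Delta$ of $\Pi$ is \emph{refuted} by a position $\gamma$ with at most $h$ blocks if no position that extends $\gamma$ and has at most $K-2k$ blocks verifies a formula of $\Delta$.
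Suppose that $\Delta$ is not refuted by any position.
Then every branch of its tree that is a position satisfies the first alternative of Lemma~\ref{lem:blocks}.
By following this tree, we can extend any of the positions below by at most $h$ blocks so that it verifies a formula of $\Delta$.

The empty cedent is refuted by the empty position.
So there is a first cedent $\Delta$ of $\Pi$ that is refuted, say by $\gamma$.
We obtain a contradiction by extending $\gamma$ so that it verifies a formula of $\Delta$.
\begin{itemize}
\item If $\Delta=\{x,\neg x\}$, decide $x$.
If $\Delta$ is a clause of $G$, make the constraint from (E2) true and decide the at most three literals of $\Delta$.
\item If $\Delta$ follows by weakening, verify a formula of the premise.
\item If $\Delta$ follows by a cut on $A$, decide $A$.
By symmetry, assume that $\neg A$ is verified.
Now verify a formula of the premise $\Delta\cup\{A\}$.
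It cannot be $A$.
\item If $\Delta=\Gamma\cup\{\bigvee\Phi\}$ follows by the disjunction rule, verify a formula of $\Gamma\cup\Phi$.
If this formula is in $\Phi$, make the at most $t$ constraints from (E4) true and decide $\bigvee\Phi$.
Then $\bigvee\Phi$ is verified.
\item If $\Delta=\Gamma\cup\{\bigwedge\Phi\}$ follows by the conjunction rule, decide $\bigwedge\Phi$.
If it is not verified, then its negation is.
By (E3), there is then an $A'\in\Phi$ such that deciding $A'$ verifies $\neg A'$.
Do so, and then verify a formula of the premise $\Gamma\cup\{A'\}$.
It lies in $\Gamma$.
\end{itemize}
Hence $\Pi$ does not exist.
\end{proof}

\noindent\textbf{Theorem~\ref{thm:main}} follows.
Suppose that an algorithm finds $\PK_d$ refutations of a 3-CNF formula $G$ in time $(|G|+S_{\min})^a$, where $S_{\min}$ is the size of a shortest one.
Apply Theorem~\ref{thm:gap} with $c:=2a$, and run the algorithm on $G$ for $S^c\ge(2S)^a$ steps.
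It outputs a correct refutation within this time exactly if $\varphi$ is satisfiable.
So 3-SAT is in $\mathrm{P}$.
For the half-depth systems, pad the refutation from the first assertion to size between $S$ and $2S$.
Its bottom fan-in is then at most the logarithm of its size, and the same argument applies with $c:=3a$.

\subparagraph{Conclusion and Open Questions.}
We showed that automating Frege systems of any fixed depth is NP-hard on 3-CNF formulas.
The proof hides the variables of a formula in grids that are just small enough for a line of the refutation to see through, and too large for any single formula in it.
This calibration ties the reduction to the depth and limits the gap that we obtain.
It remains open whether bounded-depth Frege can be automated on CNF formulas in quasi-polynomial time, under a worst-case assumption such as $\mathrm{NP}\not\subseteq\mathrm{QP}$ being the natural candidate for ruling this out.
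We also ask whether there is a single reduction for all depths whose satisfiable case yields short \emph{resolution} refutations.

\begin{thebibliography}{99}

\bibitem{ACG} N.~Arteche, G.~Carenini, and M.~Gray. Quantum automating $\mathrm{TC}^0$-Frege is LWE-hard. In \emph{CCC}, 2024.

\bibitem{AdRKR} N.~Arteche, S.~F. de~Rezende, E.~Khaniki, and K.~Risse. The proof analysis problem for constant-depth Frege. In \emph{FOCS}, 2026. arXiv:2611.08305.

\bibitem{AM} A.~Atserias and M.~M\"uller. Automating resolution is NP-hard. \emph{J. ACM}, 67(5), 2020.

\bibitem{Bar} D.~A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$. \emph{J. Comput. Syst. Sci.}, 38(1), 1989.

\bibitem{BLV} C.~Berkholz, M.~Lichter, and H.~Vinall-Smeeth. Supercritical size-width tree-like resolution trade-offs for graph isomorphism. arXiv:2407.17947, 2024.

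\bibitem{BDGMP} M.~L. Bonet, C.~Domingo, R.~Gavald\`a, A.~Maciel, and T.~Pitassi. Non-automatizability of bounded-depth Frege proofs. \emph{Comput. Complex.}, 13, 2004.

\bibitem{BPR} M.~L. Bonet, T.~Pitassi, and R.~Raz. On interpolation and automatization for Frege systems. \emph{SIAM J. Comput.}, 29(6), 2000.

\bibitem{CFI} J.~Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 12(4), 1992.

\bibitem{dRGNPRS} S.~F. de~Rezende, M.~G\"o\"os, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and D.~Sokolov. Automating algebraic proof systems is NP-hard. In \emph{STOC}, 2021. Corrected version: ECCC TR20-064, revision~2, 2022.

\bibitem{GIRS} N.~Galesi, D.~Itsykson, A.~Riazanov, and A.~Sofronova. Bounded-depth Frege complexity of Tseitin formulas for all graphs. \emph{Ann. Pure Appl. Log.}, 174(1), 2023.

\bibitem{Gar} M.~Garl\'ik. Failure of feasible disjunction property for $k$-DNF resolution and NP-hardness of automating it. In \emph{CCC}, 2024.

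\bibitem{GR} M.~Goldmann and A.~Russell. The complexity of solving equations over finite groups. \emph{Inf. Comput.}, 178(1), 2002.

\bibitem{GKMP} M.~G\"o\"os, S.~Koroth, I.~Mertz, and T.~Pitassi. Automating cutting planes is NP-hard. In \emph{STOC}, 2020.

\bibitem{GLNS} M.~Grohe, M.~Lichter, D.~Neuen, and P.~Schweitzer. Compressing CFI graphs and lower bounds for the Weisfeiler-Leman refinements. In \emph{FOCS}, 2023.

\bibitem{Has} J.~H\aa stad. On small-depth Frege proofs for Tseitin for grids. \emph{J. ACM}, 68(1), 2021.

\bibitem{HR} J.~H\aa stad and K.~Risse. On bounded depth proofs for Tseitin formulas on the grid; revisited. In \emph{FOCS}, 2022.

\bibitem{IK} R.~Impagliazzo and J.~Kraj\'i\v{c}ek. A note on conservativity relations among bounded arithmetic theories. \emph{Math. Log. Q.}, 48(3), 2002.

\bibitem{Kel} Z.~Kelley. An improved derandomization of the switching lemma. In \emph{STOC}, 2021.

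\bibitem{Kra} J.~Kraj\'i\v{c}ek. Lower bounds to the size of constant-depth propositional proofs. \emph{J. Symb. Log.}, 59(1), 1994.

\bibitem{KPW} J.~Kraj\'i\v{c}ek, P.~Pudl\'ak, and A.~Woods. An exponential lower bound to the size of bounded depth Frege proofs of the pigeonhole principle. \emph{Random Struct. Algorithms}, 7(1), 1995.

\bibitem{Pap} T.~Papamakarios. Depth-$d$ Frege systems are not automatable unless $\mathrm{P}=\mathrm{NP}$. In \emph{CCC}, 2024.

\bibitem{PWW} J.~Paris, A.~Wilkie, and A.~Woods. Provability of the pigeonhole principle and the existence of infinitely many primes. \emph{J. Symb. Log.}, 53(4), 1988.

\bibitem{PBI} T.~Pitassi, P.~Beame, and R.~Impagliazzo. Exponential lower bounds for the pigeonhole principle. \emph{Comput. Complex.}, 3, 1993.

\bibitem{Pud} P.~Pudl\'ak. On reducibility and symmetry of disjoint NP pairs. \emph{Theor. Comput. Sci.}, 295, 2003.

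\bibitem{SBI} N.~Segerlind, S.~Buss, and R.~Impagliazzo. A switching lemma for small restrictions and lower bounds for $k$-DNF resolution. \emph{SIAM J. Comput.}, 33(5), 2004.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:upper}}\label{app:upper}

We first record two standard facts about $\PK$.

\begin{lemma}\label{lem:local}
Let $\Delta_1,\dots,\Delta_j,\Delta$ be cedents of formulas of depth at most $1$ that together mention at most $b$ variables.
Suppose that $\Delta_1,\dots,\Delta_j$ logically imply $\Delta$.
Then, for every $\Gamma$, the cedent $\Gamma\cup\Delta$ can be derived from the cedents $\Gamma\cup\Delta_i$ in size polynomial in $2^b$ and in the total size of these cedents.
The derivation uses only literals, the given formulas, and their negations.
\end{lemma}
\begin{proof}
For an assignment $\beta$ to the $b$ variables, let $\bar\beta$ be the clause that is falsified exactly by $\beta$.
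If a formula $A$ of depth at most $1$ is true under $\beta$, then $\bar\beta\cup\{A\}$ follows from axioms by weakening and at most one disjunction or conjunction rule.
So we obtain $\Gamma\cup\Delta\cup\bar\beta$ if $\beta$ satisfies $\Delta$.
Otherwise, $\beta$ falsifies all formulas of some $\Delta_i$.
We then derive $\bar\beta\cup\{\neg A\}$ for all $A\in\Delta_i$, and cut these cedents against $\Gamma\cup\Delta_i$.
Finally, we cut on the $b$ variables.
\end{proof}

\noindent To \emph{derive a statement} about few variables means to derive all clauses of its canonical CNF.
Let $H$ be a CNF formula of width at most $12$.
Suppose that every variable $x$ of $H$ is replaced by a Boolean function $\hat x$ of at most $b$ new variables.
We write $\hat H$ for the union of the canonical CNFs of the substituted clauses.

\begin{lemma}\label{lem:subst}
Let $\Pi$ be a $\PK_j$ refutation of $H$, where $j\ge1$.
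\begin{enumerate}
\item The formula $\hat H$ has a $\PK_{j+1}$ refutation of bottom fan-in at most $b$ and of size polynomial in $|\Pi|$ and $2^b$.
\item If $j=1$ and every formula in $\Pi$ mentions at most $a$ variables, then $\hat H$ has a $\PK_1$ refutation of size polynomial in $|\Pi|$ and $2^{ab}$ in which every formula mentions at most $ab$ variables.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first assertion and a literal $\ell$, let $\ell^\vee$ be the set of conjunctions in the canonical DNF of $\hat\ell$.
Put $\ell^\wedge:=\{\neg A\mid A\in(\neg\ell)^\vee\}$.
Translate the other formulas by
\[
\Big(\bigvee\Phi\Big)^*:=\bigvee\ \bigcup_{A\in\Phi}A^\vee
\qquad\text{and}\qquad
\Big(\bigwedge\Phi\Big)^*:=\bigwedge\ \bigcup_{A\in\Phi}A^\wedge,
\]
where $A^\vee=A^\wedge:=\{A^*\}$ if $A$ is not a literal.
This raises the depth by at most one, and $(\neg A)^*=\neg A^*$.
A cedent $\Delta$ is translated into $\bigcup_{A\in\Delta}A^\vee$.
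Weakenings, disjunction rules, and cuts on non-literals remain inferences of the same kind.
So do conjunction rules, once each premise $\Gamma\cup\ell^\vee$ has been turned into the cedents $\Gamma\cup\{A\}$ for $A\in\ell^\wedge$.
This step, the cuts on literals, the axioms, and the clauses of $H$ are all covered by Lemma~\ref{lem:local}.

For the second assertion, replace every formula in a cedent by the conjunctions in the canonical DNF of the substituted formula.
The active formulas of each inference mention $O(ab)$ new variables, so Lemma~\ref{lem:local} applies to it.
\end{proof}

\begin{lemma}[Lemma~\ref{lem:upper} restated]
For every $d\ge1$ there is an integer $c_0=c_0(d)$ such that, for all $m\le(\log B)^d$, the formula $G_m$ has size at most $B^{c_0}$.
If $H_1$ has a resolution refutation of size at most $B$, then $G_m$ has a $\PK_d$ refutation of size at most $B^{c_0}$ and bottom fan-in at most $c_0\log B$.
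\end{lemma}
\begin{proof}
We use only that $H_1$ is a 3-CNF formula of size at most $B$, so no exponent below depends on $k$.
The formula $H_2$ and the system $\Sigma_0$ have size $O(B^4)$.
Hence $G_m$ has size $O(m^2B^4)$.
We now transform the refutation in three steps.

\subparagraph{Step 1: Twinned variables.}
For a literal $\ell$ of a variable $x$, let $\ell^{[i]}$ be the conjunction of $\ell_i$ and the negations of the literals in $[p_x\ne i]$.
Replace every literal $\ell$ in the refutation of $H_1$ by the formulas $\ell^{[1]},\dots,\ell^{[B]}$.

Let $C$ be a clause of $H_1$ or an axiom.
For every choice of indices, Lemma~\ref{lem:local} derives $\bigvee_{\ell\in C}([p_x\ne i(x)]\vee\ell^{[i(x)]})$ from $H_2$.
Weakening and eliminating the pointers gives the translation of $C$.
For a cut on $x$, consider the cedents $\{\neg(x^{[i]}),\neg((\neg x)^{[j]})\}$.
Each of them is a tautology if $i=j$, and follows from the clause $[p_x\ne i]\vee[p_x\ne j]$ otherwise.
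Using them, $O(B^2)$ cuts simulate the original cut.
So $H_2$ has a $\PK_1$ refutation of size $B^{O(1)}$ in which every formula mentions at most three variables.

\subparagraph{Step 2: Squares.}
For a variable $x$ of $H_2$, let $F$ be the variable of $\Sigma_0$ for its first occurrence.
Define $\hat x$ such that the literal at this occurrence is false exactly if $F=\ga$.
This is a function of three bits.
Going along the list of occurrences, we derive from $\Enc(\Sigma_0)$ that each occurrence has the value $\ga$ if its literal is false under $\hat x$, and the value $1$ otherwise.
Every substituted clause follows from at most nine of these statements and the equations of the clause.
All these inferences involve $O(1)$ variables, so Lemma~\ref{lem:local} derives $\hat H_2$.
By the second part of Lemma~\ref{lem:subst}, the formula $\Enc(\Sigma_0)$ has a $\PK_1$ refutation of size $B^{O(1)}$ in which every formula mentions at most nine variables.

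\subparagraph{Step 3: Grids.}
Write $m=\tau_1\cdots\tau_d$, where each $\tau_j$ is a power of $3$ and $\tau_j\le3m^{1/d}\le3\log B$.
Put $\Sigma_j:=\Sigma_{j-1}^{(\tau_j)}$, so that $\Sigma_d=\Sigma_0^{(m)}$.
In $\Enc(\Sigma_{j-1})$, replace the bits of every variable by the code of the product of its shares.
Each bit becomes a function of $3\tau_j$ bits of $\Enc(\Sigma_j)$.

We derive the substituted equations from $\Enc(\Sigma_j)$.
In the grid of an equation, move a monotone path from the bottom and right sides to the left and top sides, one unit square at a time.
For each path, derive the statement that its product equals the product along the first path.
This statement follows from the previous one and the equation of one unit square, and the inference involves $O(\tau_j)$ bits.
By Lemma~\ref{lem:local}, it has size $2^{O(\tau_j)}=B^{O(1)}$.
The last statement is the substituted equation.

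For $j=1$, the second part of Lemma~\ref{lem:subst} now gives a $\PK_1$ refutation of $\Enc(\Sigma_1)$.
For $j=2,\dots,d$, the first part gives a $\PK_j$ refutation of $\Enc(\Sigma_j)$.
Each of these $d$ steps increases the size polynomially, and the final bottom fan-in is $O(\log B)$.
The clauses of $\Enc(\Sigma_d)$ are derived from $G_m$ by eliminating pointers.
\end{proof}

\end{document}
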